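\documentclass{amsproc}
\usepackage{amssymb,amsmath,amsthm,fullpage}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{induct}[theorem]{Inductive Assumption}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Zp}{\mathbb Z_{(p)}}
\newcommand{\I}{\mathcal I}
\newcommand{\K}{\mathcal K}
\newcommand{\G}{\Gamma}
\newcommand{\h}{\mathbf h}
\newcommand{\MT}{\mathbb{CP}^\infty_{-1}}
\newcommand{\Sp}{\operatorname{Sp}}
\newcommand{\Tor}{\operatorname{Tor}}
\newcommand{\wt}{\widetilde}

\begin{document}

\title{Surfaces in a torus and the torsion in the homology of Torelli groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
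We compute the $k$th homology of the Torelli group of a surface of large genus with one boundary circle, localized at any prime $p>3k+1$. It contains $p$-torsion if and only if $p$ divides the numerator of a Bernoulli number $B_{2i}$ with $4i-3\le k$. The first example is a subgroup $\Z/691\oplus\Z/691$ in degree $21$. The computation rests on two further theorems. One relates the homology of the Torelli group to that of the space of surfaces mapping to a torus. The other says that, away from small primes, the homology of the Torelli group is a coefficient system of finite degree.
\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

Let $\Sigma_g$ be a compact oriented surface of genus $g$ with one boundary circle, and let $\G_g$ be its mapping class group. The Torelli group $\I_g$ is the kernel of the action of $\G_g$ on $H_g=H_1(\Sigma_g;\Z)$, so there is an extension
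$$1\to \I_g\to \G_g\to \Sp(H_g)\to 1 .$$
We are concerned with the problem of finding the torsion in $H_k(\I_g;\Z)$ for large $g$.

Johnson \cite{Jo} computed $H_1(\I_g;\Z)$ and found only $2$-torsion. In higher degrees, Kupers and Randal-Williams \cite{KRW} determined the algebraic part of the stable rational cohomology, and Minahan and Putman \cite{MP} computed $H_2$ rationally. Gaifullin \cite{Ga} recently proved that $H_k(\I_g;\Z)$ is finitely generated for $g\ge k+2$, and rationally algebraic in a stable range. This completes the rational calculation. The $2$-torsion has been studied by means of the Birman--Craggs--Johnson homomorphism; see \cite{Vl}. We know of no earlier result that produces odd torsion in large genus, or that excludes it at a specified prime in a degree $k\ge2$.

To state our main theorem, let $N_i$ be the numerator of the Bernoulli number $B_{2i}$, and form the product of Eilenberg--MacLane spaces
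$$\K=\prod_{i\ge1}K(\Z,4i)\times K\big(\Z/N_i\oplus K_{4i-2}(\Z),\,4i-3\big).$$
In section 3.3 we define polynomials $\tau_n(g)$ of degree $3n$ with positive leading coefficient. The first two are $\tau_0=1$ and $\tau_1=\binom{2g}{3}$.

\begin{theorem}\label{main}
For each $k\ge1$ there is a $g_0$ such that, for all $g\ge g_0$ and all primes $p>3k+1$,
$$H_k(\I_g;\Zp)\;\cong\;\bigoplus_{j=0}^k H_j(\K;\Zp)^{\oplus\,\tau_{k-j}(g)} .$$
\end{theorem}

Comparing ranks shows that $\sum_n\tau_n(g)x^n$ is the stable rational Poincar\'e series of $\I_g$ multiplied by $\prod_{i\geq 1}(1-x^{4i})$. The new information is the torsion.

\begin{corollary}\label{torsion}
Let $g\ge g_0$ and $p>3k+1$. Then $H_k(\I_g;\Z)$ has $p$-torsion if and only if $p$ divides $N_i$ for some $i$ with $4i-3\le k$. If $k=4i-3$ for the least such $i$, the $p$-primary torsion subgroup is $(\Z/N_i\oplus K_{4i-2}(\Z))\otimes\Zp$.
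\end{corollary}

Thus for $k\le20$ and $g$ large, all torsion in $H_k(\I_g;\Z)$ is at primes $p\le 3k+1$. In particular $H_2$ has no $p$-torsion for $p\ge11$. Since $N_6=691$ and $K_{22}(\Z)=\Z/691$, the $691$-primary torsion of $H_{21}(\I_g;\Z)$ is $(\Z/691)^2$. The prime $3617$ first occurs in degree $29$. We do not determine the torsion at primes $p\le 3k+1$, and our $g_0$ is not explicit.

The method comes from the work of Cohen and Madsen \cite{CM} on the space of surfaces in a simply connected background space $X$. That space fibers over $B\G_g$, with a mapping space as fiber. Their idea is to treat the homology of the fiber as a coefficient system of finite degree. It leads to the identification of the stable homology of the total space with that of $\Omega^\infty(\MT\wedge X_+)$. We take $X$ to be a torus. The space of surfaces then also fibers over the classifying space of a symplectic group, and the fiber is $B\I_\infty$. This time the total space is known and the fiber is not, so we run the argument backwards.

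The outcome is our second theorem. Let $H$ be a symplectic lattice and put $T=K(H,1)$. Let $Y_H$ be a path component of $\Omega^\infty(\MT\wedge T)$, and let $\Phi$ be the homotopy fiber of $B\G_\infty^+\to B\Sp_\infty(\Z)^+$. Write $\I(H\oplus H_\infty)$ for the stable Torelli group, with the homology of the surface split as indicated.

\begin{theorem}\label{torus}
For $p>3k+1$ there is an isomorphism of $\Sp(H)$-modules
$$H_k\big(\I(H\oplus H_\infty);\Zp\big)_{\Sp(H_\infty)}\;\cong\;\bigoplus_{j=0}^kH_j(\Phi;\Zp)\otimes H_{k-j}(Y_H;\Zp),$$
where $\Sp(H)$ acts trivially on $H_j(\Phi;\Zp)$.
\end{theorem}

Both theorems depend on the following finiteness result, which plays the part of the finite degree condition in \cite{CM}.

\begin{theorem}\label{finite}
Let $R=\Z[1/(3k+1)!]$ and $j\le k$. The groups $H_j(\I_g;R)$, for $g\ge j+3$, form a finitely generated FI-module.
\end{theorem}

Several ideas below are due to others. Recovering the rational cohomology of Torelli groups from twisted homology is the strategy of \cite{KRW}. The unipotence of transvections is Gaifullin's \cite{Ga}, and the passage from finite degree to bounded generation is that of Miller, Patzt and Wilson \cite{MPW}. Proposition \ref{top} is a $p$-local form of a classification theorem of Djament and Vespa \cite{DV2}. The appearance of $K$-theory has a precedent in the work of Calegari \cite{Ca} and Randal-Williams \cite{RW} on the mod $p$ homology of congruence subgroups.

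We prove the theorems in reverse order. Section 1 contains the proof of Theorem \ref{finite}. In section 2 we show that taking stable coinvariants has no higher homology, in a range, on the coefficient systems that arise. In section 3 we apply this to surfaces in a torus and obtain Theorems \ref{torus} and \ref{main}.

\section{The homology of the Torelli group as a coefficient system}

This section is devoted to Theorem \ref{finite}. We first fix our language, and then argue by induction on the homological degree.

\subsection{Symplectic lattices and coefficient systems}

A \emph{lattice} is a finitely generated free abelian group. It is \emph{symplectic} if it carries a unimodular alternating form. Let $\h$ be the hyperbolic plane, and identify $H_g$ with $\h^g$. We call its summands \emph{planes}, and write $e_i,f_i$ for the standard basis of the $i$th plane. Put $H_\infty=\bigcup H_g$ and $\Sp(H_\infty)=\bigcup\Sp(H_g)$.

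\begin{definition}
Let $R\subset\Q$ be a subring. A \emph{coefficient system} is a functor $F$ from symplectic lattices and isometric embeddings to $R$-modules. We extend it to $H\oplus H_\infty$ by passing to the colimit. It is \emph{finite} if the FI-module $S\mapsto F(\h^S)$ is finitely generated. This means that each $F(H_g)$ is finitely generated, and that for some $c$ each $F(H_g)$ is spanned by the images of the $F(\h^S)$ with $|S|\le c$.
\end{definition}

Submodules of finitely generated FI-modules over $R$ are finitely generated \cite{CEFN}. Hence subquotients of finite systems are finite, the torsion of a finite system has bounded exponent, and a finite system with $F(H_\infty)=0$ vanishes in large genus. Moreover, a finite system has finite degree in large genus. Indeed, the kernel of $F\to F(\h\oplus-)$ vanishes in large genus, and the cokernel is finite with a smaller $c$, or zero if $c=0$.

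Put $F_j(H_g)=H_j(\I_g;R)$ for $g\ge j+3$, and $F_j(H_g)=0$ otherwise. Mapping classes with disjoint supports commute, so $F_j$ is a coefficient system; see \cite{MPW}.

For vectors $x,y$ with $\langle x,y\rangle=0$, define
$$t_x(v)=v+\langle v,x\rangle x,\qquad E(x,y)(v)=v+\langle v,x\rangle y+\langle v,y\rangle x .$$
The transvections $t_x$ generate the symplectic group. Direct calculation gives $E(x,y)=E(y,x)$ and
\begin{equation}\label{eichler}
E(x,y)=t_{x+y}\,t_x^{-1}t_y^{-1},\qquad E(x,y)E(x,y')=E(x,y+y')\,t_x^{\langle y',y\rangle}.
\end{equation}
The three transvections in the first formula commute.

\begin{proposition}[Gaifullin \cite{Ga}]\label{gai}
For $g\ge j+3$ the group $H_j(\I_g;\Z)$ is finitely generated, and $(t_x-1)^{j+1}$ acts on it as zero for every $x\in H_g$.
\end{proposition}

We need this exponent for a surface with boundary, so we recall the proof of the second statement. We may assume $x$ is primitive. Consider the complex of disjoint oriented curves in the class $x$. For a closed surface it is $(g-3)$-acyclic, by a theorem of Minahan; see \cite{Ga}. The complex for $\Sigma_g$ maps to this one with trees as fibers \cite{KLS}, so it is also $(g-3)$-acyclic. Thus $H_j(\I_g)$ has a filtration of length $j+1$ by subquotients of sums of homology groups of simplex stabilizers.

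The stabilizer of a simplex $\sigma$ fixes each of its curves, because the complementary regions are cyclically ordered and exactly one contains $\partial\Sigma_g$. On the summand belonging to $\sigma$ we may represent $t_x^{\pm1}$ by the Dehn twist about a curve of $\sigma$. This twist centralizes the stabilizer, so it acts trivially on that summand. The statement follows.

\subsection{The inductive step}

Let $R=\Z[1/(3k+1)!]$ and fix $j\le k$.

\begin{induct}\label{assume}
The system $F_s$ is finite for every $s<j$.
\end{induct}

We show in two steps that $F_j$ is finite.

\begin{lemma}\label{generate}
There is an $a\ge j+3$ such that, for $g\ge a$, the module $F_j(H_g)$ is spanned by the $\Sp(H_g)$-translates of the image of $F_j(H_a)$.
\end{lemma}

\begin{proof}
The semisimplicial set of tethered handles in $\Sigma_g$ has $\G_g/\G_{g-r-1}$ as its set of $r$-simplices, and it is $\frac{g-3}{2}$-connected \cite{HV,RWW}. Take $g$ large compared with $j$. The action of $\I_g$ gives a spectral sequence which, in total degrees at most $j$, converges to zero and has
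$$E^1_{r,s}=\bigoplus_{\iota:\h^{r+1}\to H_g}F_s(\iota^\perp),\qquad r\ge-1 .$$
Here $\iota^\perp$ is the orthogonal complement of the image of $\iota$. Row $s$ is the central stability complex of $F_s$. By \cite[\S3]{MPW}, for a system of finite degree this complex is exact in any given range of degrees once $g$ is large. This applies to the rows $s<j$ by Assumption \ref{assume}. Therefore $d^1:E^1_{0,j}\to E^1_{-1,j}=F_j(H_g)$ is onto for all large $g$. Now iterate.
\end{proof}

\begin{lemma}\label{coordinates}
With $a$ as above and $g>a$, the module $F_j(H_g)$ is spanned by the images of the $F_j(\h^S)$ with $|S|\le a+1+9aj$.
\end{lemma}

\begin{proof}
Write $H_g=H'\oplus H''$ with $H'=H_{a+1}$. Call $E(x,y)$ \emph{mixed} if $x\in H'$ and $y\in H''$. We claim that any $\gamma\in\Sp(H_g)$ agrees on $H_a$ with a product of elements of $\Sp(H')$ and at most $3a$ mixed transformations.

Write $\gamma e_1=u'+u''$. Using $\Sp(H')$, make $u'$ a multiple of $e_1$. A suitable $E(e_2,y)$ then adds $ne_2$ to $u'$, where $n$ is the greatest common divisor of the coordinates of $u''$. Now $u'$ is primitive, and we move it to $e_1$. Applying $E(f_1,-u'')$ removes $u''$. Next, one transformation $E(e_1,y)$ removes the $H''$-component of the image of $f_1$, and an element of $\Sp(H')$ fixing $e_1$ carries the result to $f_1$. Repeating this in the complement of the first plane proves the claim.

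Consider a mixed $E(x,y)$, and let $y_i$ be the components of $y$ in the planes of $H''$. By \eqref{eichler} the elements $u_i=E(x,y_i)$ commute, and their product is $E(x,y)$. Every element $u$ of the group they generate has the form $E(x,y')$. So $(u-1)^m=0$ on $F_j(H_g)$ for $m=3j+1$, by \eqref{eichler} and Proposition \ref{gai}.

Let $\mathfrak a$ be the ideal generated by the $u_i-1$ in the commutative $R$-algebra of operators generated by the $u_i$. It is nilpotent. Taking $u=\prod u_i^{n_i}$ shows that $(\sum n_i(u_i-1))^m\in\mathfrak a^{m+1}$ for all integers $n_i$. Since $m!$ is invertible in $R$, polarization gives $\mathfrak a^m=\mathfrak a^{m+1}$, and so $\mathfrak a^m=0$. Hence on $F_j(H_g)$
$$E(x,y)=\sum_{|J|\le 3j}\ \prod_{i\in J}(u_i-1).$$

Let $v$ come from $F_j(H_a)$, and expand each mixed factor of $\gamma$ in this way. Then $\gamma v$ is a sum of terms, each of which involves $H'$ and at most $3a\cdot3j$ further planes. The lemma now follows from Lemma \ref{generate}.
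\end{proof}

Together with the finite generation in Proposition \ref{gai}, Lemma \ref{coordinates} shows that $F_j$ is finite. This completes the induction, and with it the proof of Theorem \ref{finite}.

\section{The homology of the symplectic group with twisted coefficients}

In this section $p$ is an odd prime and $R=\Zp$. Call a coefficient system \emph{admissible} if it is finite and all transvections act unipotently on its values. Subquotients of admissible systems are admissible.

The \emph{sign} of a plane is the automorphism which is $-1$ on that plane and the identity on the others. When $d$ planes have been singled out, a superscript $-$ denotes the summand on which all $d$ of their signs act by $-1$. Passing to this summand is an exact functor.

\begin{definition}
A system $F$ has \emph{weight} $\le d$ if $F(\h^{d+1}\oplus H_\infty)^-=0$. For any system we put
$$\wt F(H)=F(H\oplus H_\infty)_{\Sp(H_\infty)} .$$
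\end{definition}

A finite system has finite weight, since an element supported on $c$ planes is fixed by one of any $c+1$ signs. Its modules $\wt F(H)$ are finitely generated. Weight $\le-1$ means that $F(H_\infty)=0$.

Let $A$ be the homotopy fiber of $B\Sp(H_\infty)\to B\Sp(H_\infty)^+$. The space $A$ is acyclic, and the base is simply connected. The group $\pi_1A$ maps onto $\Sp(H_\infty)$, so $H_0(A;-)$ is the functor of coinvariants. We will prove the following.

\begin{theorem}\label{acyclic}
If $F$ is admissible of weight $\le d<p$, then $H_i(A;F(H_\infty))=0$ for $0<i\le 2p-2-d$.
\end{theorem}

The shifted system $F(H\oplus-)$ is again admissible of weight $\le d$. So the case $i=1$ gives:

\begin{corollary}\label{exact}
The functor $F\mapsto\wt F(H)$ is exact on admissible systems of weight $<p$.
\end{corollary}

The proof of Theorem \ref{acyclic} has two parts. We first reduce to tensor powers, and then compute.

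\subsection{The top weight}

\begin{lemma}\label{trivial}
If $F$ is admissible of weight $\le d$, then $\Sp(H_\infty)$ acts trivially on $F(\h^d\oplus H_\infty)^-$.
\end{lemma}

\begin{proof}
The signs of $H_\infty$ act trivially, by the definition of weight. If $x$ and $y$ lie in different planes, the sign of the plane of $x$ conjugates $E(x,y)$ to its inverse. So $E(x,2y)$ acts trivially. By \eqref{eichler}, the commutator of $E(e_1,2e_2)$ and $E(e_1,2f_2)$ is $t_{e_1}^{\pm8}$. Since $t_{e_1}$ is locally unipotent and $2$ is invertible, $t_{e_1}$ acts trivially. Its conjugates generate the group.
\end{proof}

For a $\Zp[\mathfrak S_d]$-module $M$, let $S_M(V)=(V^{\otimes d}\otimes M)^{\mathfrak S_d}$. If $M$ is finitely generated, this is an admissible system of weight $\le d$.

\begin{proposition}\label{top}
Let $F$ be admissible of weight $\le d$. There are a finitely generated $\Zp[\mathfrak S_d]$-module $M$ and a map $F\to S_M$ whose kernel and cokernel have weight $\le d-1$. If $pF=0$, then $pM=0$.
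\end{proposition}

\begin{proof}
\emph{Step 1. We map $F$ to a functor defined on all homomorphisms.}
Every lattice with an alternating form embeds isometrically in $H_\infty$ as a direct summand, and the embedding is unique up to $\Sp(H_\infty)$. For uniqueness, choose vectors dual to a basis of the summand, and make them pairwise orthogonal by adding vectors from unused planes. Together with the summand they span a unimodular sublattice, whose form depends only on the given one.

Let $\phi:H\to H'$ be any homomorphism between symplectic lattices. We can therefore choose a split injection $\psi:H\to H_\infty$ such that $(\phi,\psi):H\to H'\oplus H_\infty$ is isometric. This induces a map $\phi_*:\wt F(H)\to\wt F(H')$ which does not depend on $\psi$, and $(\phi\phi')_*=\phi_*\phi'_*$. In particular $\epsilon=\mathrm{id}_*$ is idempotent. Its image $X(H)$ is a functor on lattices of even rank and all homomorphisms. We extend $X$ to all lattices by splitting idempotents. The formula $v\mapsto\epsilon[v]$ defines a map of coefficient systems $F\to X$.

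\emph{Step 2. This map is an isomorphism in weight $d$.}
Put $M'=F(\h^d\oplus H_\infty)^-$ and $H=\h^d\oplus H_n$. By Lemma \ref{trivial}, $\wt F(H)^-=M'$ for every $n$. We show that $\epsilon$ is the identity on it.

Let $y_1,y_2,\dots$ be the standard basis of $H$, and let $x_1,x_2,\dots$ be primitive vectors in distinct unused planes of $H_\infty$. Then $\epsilon$ is induced by $\prod E(x_i,y_i)$. Write
$$C(x,y)=\tfrac12\big(E(x,y)+E(x,y)^{-1}\big),\qquad D(x,y)=\tfrac12\big(E(x,y)-E(x,y)^{-1}\big).$$
In the coinvariants we may average over the sign of the plane of $x_i$. This replaces $E(x_i,y_i)$ by $C(x_i,y_i)$.

Fix $y=y_i$. The operator $C(x,y)$ commutes with the signs of $H$, so it preserves $M'$. By Lemma \ref{trivial}, its restriction $q$ to $M'$ is the same for all primitive $x\in H_\infty$. For primitive $x,x'$ in distinct planes, \eqref{eichler} gives
$$C(x+x',y)=C(x,y)C(x',y)+D(x,y)D(x',y).$$
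The last term preserves the signs of $H$ and reverses the signs of the planes of $x$ and $x'$. It thus carries $M'$ into a summand where $d+2$ signs act by $-1$, and that summand is zero. So $q=q^2$. But $q$ is locally unipotent by \eqref{eichler}, and hence $q=1$.

It follows that $X(\h^d\oplus H_n)^-=M'$ for all $n$. So $F\to X$ induces an isomorphism on the weight $d$ summands at $\h^d\oplus H_\infty$.

\emph{Step 3. We map $X$ to $S_M$.}
Let $M=X(\Z^d)^-$, where the signs are now those of the $d$ coordinates. It is a finitely generated $\mathfrak S_d$-module. Passing to retracts in Step 2, we see that $M\to X(\Z^d\oplus W)^-$ is an isomorphism for every lattice $W$. Similarly $X(\Z^{d+1}\oplus W)^-=0$.

Consider the summand $X(V_1\oplus\dots\oplus V_d)^-$ on which each $-\mathrm{id}_{V_i}$ acts by $-1$. Choose bases of the $V_i$, and decompose it under the coordinate signs. In a nonzero eigenspace exactly one coordinate sign of each $V_i$ is $-1$, and that eigenspace is a copy of $M$. So this functor is additive in each variable, and it is therefore $V_1\otimes\dots\otimes V_d\otimes M$.

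The diagonal $V\to V^d$, followed by projection to this summand, defines a map $X(V)\to S_M(V)$. For $V=\Z^d$ it restricts to the identity $M=X(\Z^d)^-\to S_M(\Z^d)^-=M$. By naturality and additivity it is an isomorphism on the weight $d$ summands at $\h^d\oplus H_n$. The composite $F\to X\to S_M$ has the required properties.
\end{proof}

\subsection{Tensor powers}

Let $P_d$ be the free abelian group on the perfect matchings of $\{1,\dots,d\}$. Contracting with the symplectic form gives a surjection $H_\infty^{\otimes d}\to P_d$. Let $L_d$ be its kernel.

\begin{proposition}\label{tensor}
$H_i(\Sp(H_\infty);L_d\otimes\Zp)=0$ for $i\le2p-2$.
\end{proposition}

\begin{proof}
Let $G\subset\Sp(H_\infty)$ be the subgroup preserving the standard quadratic refinement of the form. In genus $g$ its index is $2^{g-1}(2^g+1)$, which is prime to $p$ when $p-1$ divides $g$. By transfer and passage to the colimit, it suffices to prove the statement for $G$.

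We use the following results of Djament and Vespa \cite{DV1} and Djament \cite{Dj}. Let $\mathcal L$ be the category of lattices and homomorphisms. Let $Q(V)$ be the group of $(-1)$-quadratic forms on $V$, that is, bilinear forms modulo those of the form $b+b^t$. Let $\mathcal H$ be the category of lattices with a nondegenerate such form. For every functor $F$ on $\mathcal H$ there is a natural isomorphism
$$H_*(G;F(H_\infty))\cong H_*(G\times\mathcal H;F),$$
with $G$ acting trivially on the right. If $F$ comes from a polynomial functor on $\mathcal L$, then also
$$H_*(\mathcal H;F)\cong\Tor^{\mathcal L}_*(\Z[Q],F).$$

We compute the last group $p$-locally for $F(V)=V^{\otimes d}$. By the adjunction between sum and diagonal, it is $\Tor$ over $\mathcal L^d$ of the functors $V_1\otimes\dots\otimes V_d$ and
$$\Z[Q(V_1\oplus\dots\oplus V_d)]=\bigotimes_i\Z[Q(V_i)]\otimes\bigotimes_{i<j}\Z[(V_i\otimes V_j)^*].$$
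Split each group ring into $\Z$ and its augmentation ideal. The resulting summands are indexed by graphs on $\{1,\dots,d\}$, with a loop or an edge for each augmentation ideal. Compute $\Tor$ in the variable $V_i$ first.
\begin{enumerate}
\item If nothing meets the vertex $i$, the summand is constant in $V_i$, and $\Tor$ vanishes.
\item If two or more loops or edges meet $i$, the summand is a tensor product of reduced functors of $V_i$. Then $\Tor$ vanishes by Pirashvili's lemma \cite{Pi}.
\item If only a loop meets $i$, then $-\mathrm{id}_{V_i}$ acts as $1$ on one functor and as $-1$ on the other. So $\Tor$ is killed by $2$.
\end{enumerate}
Only perfect matchings remain. The functor $\Z[\operatorname{Hom}(V,W^*)]$ is representable in $V$. Hence each edge contributes a K\"unneth factor $\Tor_*^{\mathcal L}(W^*,W)$, which is the Mac Lane homology of $\Z$. This is $\Z$ in degree $0$, is $\Z/n$ in degree $2n-1$, and vanishes otherwise \cite{FP}.

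Thus $H_i(\mathcal H;F)\otimes\Zp$ vanishes for $0<i\le 2p-2$, and in degree $0$ it is free of the same rank as $P_d$. A constant functor on $\mathcal H$ has no higher homology, since $\mathcal H$ has an initial object. The contraction $F\to P_d$ is onto on $H_0(\mathcal H;-)$. It therefore induces a $p$-local isomorphism on $H_i(\mathcal H;-)$ for $i\le2p-2$, and a surjection for $i=2p-1$. The same then holds for $H_i(G\times\mathcal H;-)$, and the proposition follows.
\end{proof}

\subsection{The proof of Theorem \ref{acyclic}}

Let $M$ be a $\Zp$-module. By Proposition \ref{tensor} and universal coefficients, $H_i(\Sp(H_\infty);L_d\otimes M)=0$ for $i\le2p-2$. The base of the fibration $A\to B\Sp(H_\infty)\to B\Sp(H_\infty)^+$ is simply connected. So the first nonzero twisted homology groups of the fiber and of the total space agree, and $H_i(A;L_d\otimes M)=0$ for $i\le2p-2$. As $A$ is acyclic, we get
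$$H_i(A;H_\infty^{\otimes d}\otimes M)=0\qquad\text{for }0<i\le2p-2 .$$
If $M$ is an $\mathfrak S_d$-module and $d<p$, the same holds for the direct summand $S_M(H_\infty)$.

Now induct on $d$, the case $d=-1$ being trivial. Proposition \ref{top} gives an exact sequence
$$0\to F'\to F\to S_M\to F''\to0,$$
with $F'$ and $F''$ admissible of weight $\le d-1$. For $0<i\le2p-2-d$, the groups $H_i(A;F')$, $H_i(A;S_M)$ and $H_{i+1}(A;F'')$, evaluated at $H_\infty$, all vanish. Hence so does $H_i(A;F(H_\infty))$. \qed

\section{The space of surfaces in a torus}

We now prove Theorems \ref{torus} and \ref{main}. Fix $k\ge1$ and a prime $p>3k+1$. Homology has coefficients in $\Zp$ unless others are shown. By Theorem \ref{finite} and Proposition \ref{gai}, the systems $F_j$ with $j\le k$ are admissible.

\subsection{The proof of Theorem \ref{torus}}

Let $H=H_g$ and $T=K(H,1)$. Regard $\G_\infty$ as acting on $H\oplus H_\infty$, with $\G_g$ acting on the first summand. Let $P_H\subset\G_\infty$ be the preimage of $\Sp(H_\infty)$. This is a partial Torelli group in the sense of Putman \cite{Pu}, and there is an extension
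\begin{equation}\label{ext}
1\to\I(H\oplus H_\infty)\to P_H\to\Sp(H_\infty)\to1 .
\end{equation}

The projection $H\oplus H_n\to H$ determines a map $(\Sigma_{g+n},\partial)\to(T,*)$, and the mapping space has contractible components. So $BP_H$ is a component of the space of surfaces in $T$, stabilized by handles on which the map is constant.

The theorem of \cite{CM} assumes a simply connected background. Galatius and Randal-Williams \cite[Theorem 1.5]{GRW} showed that, after this stabilization, it is enough for the map from the surface to be onto on fundamental groups. That is the case here. So $BP_H$ maps by a homology isomorphism to a component of
$$\Omega^\infty(\MT\wedge T_+)=\Omega^\infty\MT\times\Omega^\infty(\MT\wedge T).$$
The first coordinate forgets the map to $T$. By the Madsen--Weiss theorem \cite{MW}, we obtain a homology isomorphism
\begin{equation}\label{split}
BP_H\to B\G_\infty\times Y_H .
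\end{equation}
An element of $\G_g$ acts on $BP_H$ and $B\G_\infty$ by conjugation, and on $Y_H$ through its action on $T$. The map \eqref{split} is equivariant up to homotopy. Translation identifies $Y_H$ with the zero component, also equivariantly up to homotopy.

Let $\mathcal Y_*(H)$ be the free graded commutative $\Q$-algebra with generating spaces $\Lambda^bH\otimes\Q$ in degree $2a+b$, one for each pair $(a,b)$ with $a\ge-1$, $b\ge1$ and $2a+b\ge1$. Since $b\le3(2a+b)$, with equality only for $(a,b)=(-1,3)$, the functor $\mathcal Y_n$ has degree exactly $3n$.

\begin{lemma}\label{Y}
For $n\le k$ the module $H_n(Y_H)$ is free over $\Zp$, and its rationalization is $\mathcal Y_n(H)$.
\end{lemma}

\begin{proof}
The spectrum $\MT\wedge T$ has bottom cells in degree $-1$. Its homology is the sum of the groups $\Lambda^bH$, in degrees $2a+b$, over $a\ge-1$ and $b\ge1$. The map from the $p$-local sphere spectrum to $H\Zp$ is $(2p-3)$-connected. So below degree $2p-4$, the space $Y_H$ is $p$-locally the product of the Eilenberg--MacLane spaces on these groups in positive degrees. The homology of $K(\Zp,m)$ is torsion free below degree $m+2p-2$, and $k\le 2p-5$.
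\end{proof}

\begin{proposition}\label{weight}
For $j\le k$ the system $F_j$ has weight $\le3j$.
\end{proposition}

\begin{proof}
Assume this in degrees less than $j$. Let $d$ be least such that $F_j$ has weight $\le d$, and suppose that $d>3j$. Take $H=\h^d$. The group $\Sp(H)$ acts on the spectral sequence of \eqref{ext},
$$H_r\big(\Sp(H_\infty);F_s(H\oplus H_\infty)\big)\Longrightarrow H_{r+s}(P_H).$$
Pass to the summand on which the $d$ signs act by $-1$. The rows $s<j$ vanish. Using Lemma \ref{trivial}, we find that
$$H_j(P_H)^-=F_j(H\oplus H_\infty)^-\neq0 .$$
On the other hand, $\Sp(H)$ acts trivially on $H_*(\G_\infty)$. For $n\le j$ we have $H_n(Y_H)^-=0$, since $H_n(Y_H)$ is a lattice in a functor of degree $3n<d$. So $H_j(P_H)^-=0$ by \eqref{split}, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{torus}]
Using a functorial plus construction, let $E_H$ and $E$ be the homotopy fibers of
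$$BP_H\to B\Sp(H_\infty)^+\qquad\text{and}\qquad B\G_\infty\to B\Sp(H\oplus H_\infty)^+ .$$
The two bases are simply connected. The map between them is an equivalence, since on each finite stage the inclusion of groups is conjugate to the standard one. Comparing fibrations and using \eqref{split}, we see that $E_H\to E\times Y_H$ is a homology isomorphism. The same holds for $E\to\Phi$.

There is a fibration $B\I(H\oplus H_\infty)\to E_H\to A$, with spectral sequence
$$E^2_{r,s}=H_r\big(A;F_s(H\oplus H_\infty)\big)\Longrightarrow H_{r+s}(E_H).$$
If $r>0$ and $r+s\le k+1$, then $r+3s\le3k+1\le2p-2$. So $E^2_{r,s}=0$ by Theorem \ref{acyclic} and Proposition \ref{weight}. Hence $H_j(E_H)\cong\wt F_j(H)$ for $j\le k$, compatibly with the action of $\G_g$.

The same argument identifies $H_j(E)$ with the coinvariants of $F_j(H\oplus H_\infty)$ under all of $\Sp(H\oplus H_\infty)$. Thus $\G_g$ acts trivially on $H_j(E)$. The theorem now follows from Lemma \ref{Y} and the K\"unneth formula.
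\end{proof}

\subsection{The homotopy type of $\Phi$}

\begin{proposition}\label{fiber}
$H_j(\Phi)\cong H_j(\K)$ for $j\le k$.
\end{proposition}

\begin{proof}
Localize all spaces at $p$, and let the products below run over the Eilenberg--MacLane spaces of degree at most $k+2$. Note that $k+2<2p-5$, and that $2i<p-1$ whenever $4i-2\le k+2$.

As in Lemma \ref{Y}, the Madsen--Weiss theorem shows that the classes $\kappa_m$ give a map
$$B\G_\infty^+\to\prod_m K(\Zp,2m)$$
which is an isomorphism on $\pi_n$ for $n\le k+2$. In particular the cohomology of $B\G_\infty$ is torsion free in this range.

The Hodge bundle and the inclusion in the general linear group give a map $B\Sp_\infty(\Z)^+\to BU\times BGL(\Z)^+$. At odd primes it identifies $\pi_nB\Sp_\infty(\Z)^+$ with $\pi_nBU\oplus K_n(\Z)$ for $n\equiv2$ mod $4$, and with $K_n(\Z)$ for $n\equiv3$ mod $4$. The other homotopy groups vanish. See \cite[\S3]{FGV} for these facts. Furthermore, when $2i<p-1$ the group $K_{4i-1}(\Z)_{(p)}$ is zero, and the order of $K_{4i-2}(\Z)_{(p)}$ is the $p$-part of $N_i$ \cite{We}.

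The space $BGL(\Z)^+$ is an infinite loop space, so in our range it splits as a product of Eilenberg--MacLane spaces. Choose classes $u_i\in H^{4i-2}(BGL(\Z)^+;K_{4i-2}(\Z)_{(p)})$ inducing the identity on $\pi_{4i-2}$. Together with the Chern characters $ch_{2i-1}$ of the Hodge bundle, they give a map
$$B\Sp_\infty(\Z)^+\to\prod_i K(\Zp,4i-2)\times K(K_{4i-2}(\Z)_{(p)},4i-2)$$
which is an isomorphism on $\pi_n$ for $n\le k+2$.

We pull these classes back to $B\G_\infty$. Mumford's formula \cite{Mu} reads
$$ch_{2i-1}=\pm\frac{B_{2i}}{(2i)!}\,\kappa_{2i-1}.$$
It holds over $\Zp$ because there is no torsion, and the coefficient is $N_i$ times a unit. By the index theorem of Dwyer, Weiss and Williams \cite{DWW}, the map to $K(\Z)$ defined by the fiberwise homology of a smooth bundle of compact manifolds factors through $QS^0$. The components of $QS^0$ are $p$-locally acyclic below degree $2p-3$. So the classes $u_i$ pull back to zero.

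In our range, then, $B\G_\infty^+\to B\Sp_\infty(\Z)^+$ is a map between products of Eilenberg--MacLane spaces. It discards the factors $K(\Zp,4i)$, multiplies $K(\Zp,4i-2)$ by $N_i$ up to a unit, and is constant in the $K$-theory coordinates. Its fiber agrees with $\K$ through degree $k+1$.
\end{proof}

\subsection{Removing the coinvariants and the proof of Theorem \ref{main}}

Let $\mathcal S$ be the free abelian group on the irreducible rational Schur functors. The coinvariants of $(H\oplus H_\infty)^{\otimes n}\otimes\Q$ under $\Sp(H_\infty)$ are a sum of copies of $H^{\otimes(n-2r)}\otimes\Q$, one for each choice of $r$ disjoint pairs of factors. So for a Schur functor $s$, the functor $\wt s$ is $s$ plus Schur functors of lower degree. Hence $s\mapsto\wt s$ is an automorphism of $\mathcal S$.

\begin{definition}
Define $\tau_n\in\mathcal S$ by $\wt\tau_n=\mathcal Y_n$, and put $\tau_n(g)=\dim\tau_n(H_g)$.
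\end{definition}

The parts of $\tau_n$ and $\mathcal Y_n$ of top degree agree. So $\tau_n(g)$ is a polynomial of degree $3n$ with positive leading coefficient. For example, $\mathcal Y_1=\Lambda^3+\Lambda^1$ and $\tau_1=\Lambda^3$, in agreement with \cite{Jo}.

\begin{lemma}\label{character}
Let $F$ be admissible of weight $\le d<p$, with $pF=0$. There is an $s\in\mathcal S$ of degree $\le d$ with the following properties.
\begin{enumerate}
\item $\dim F(H_g)=\dim s(H_g)$ for large $g$.
\item For every $H$, the Brauer character of $\wt F(H)$ agrees with the character of $\wt s(H)$ on the elements of $\Sp(H)$ of finite order prime to $p$.
\end{enumerate}
Among elements of degree $\le d$, property {\rm(2)} determines $s$.
\end{lemma}

\begin{proof}
Both properties are additive in exact sequences, the second by Corollary \ref{exact}. They hold with $s=0$ in weight $\le-1$. By Proposition \ref{top} and induction on $d$, we may assume that $F=S_M$.

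As $d<p$, the module $M$ is the reduction of a $\Zp[\mathfrak S_d]$-module $M_0$ which is free over $\Zp$. Put $s=S_{M_0}\otimes\Q$. Property (1) is clear. By Corollary \ref{exact}, $\wt S_{M_0}(H)$ is torsion free. Its reduction is $\wt F(H)$ and its rationalization is $\wt s(H)$, which gives (2).

The character of $\wt s$ is a polynomial in the first $d$ power sums of the eigenvalues. On permutations of the planes whose cycles have length at most $d$, these power sums take a Zariski dense set of values. So (2) determines $\wt s$, and hence $s$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
We first keep $p$ fixed. For a $\Zp$-module $B$, write $B[m]=p^mB/p^{m+1}B$. A finitely generated $\Zp$-module is determined up to isomorphism by the dimensions of the $B[m]$, $m\ge0$. Put $r_{j,m}=\dim H_j(\K)[m]$.

The system $F_k[m]$ is admissible of weight $\le3k<p$. By Corollary \ref{exact}, Theorem \ref{torus} and Proposition \ref{fiber},
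$$\wt{F_k[m]}(H)\cong\wt F_k(H)[m]\cong\bigoplus_{j=0}^kH_j(\K)[m]\otimes H_{k-j}(Y_H).$$
By Lemma \ref{Y}, the Brauer character of the right side is the character of $\sum_jr_{j,m}\mathcal Y_{k-j}$. So the element that Lemma \ref{character} attaches to $F_k[m]$ is $\sum_jr_{j,m}\tau_{k-j}$. Therefore
$$\dim H_k(\I_g)[m]=\sum_{j=0}^kr_{j,m}\,\tau_{k-j}(g)\qquad\text{for large } g .$$
The torsion of $F_k$ has bounded exponent, as does that of the $H_j(\K)$. So beyond some value of $m$ neither side depends on $m$, and one bound on $g$ works for all $m$. This proves the theorem at the prime $p$.

It remains to choose $g_0$ independently of $p$. By Theorem \ref{finite}, only finitely many primes $p>3k+1$ occur in the torsion of the groups $H_k(\I_g;\Z)$ with $g\ge k+3$. Choose $g_0\geq k+3$ so that it works for these primes and for one further prime, and so that $\tau_n(g)>0$ for $n\le k$ and $g\ge g_0$.

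For any other $p$, the left side of the asserted isomorphism is free. The case already proved then shows that the $H_j(\K)$ with $j\le k$ are free, so the right side is free as well. The two ranks do not depend on $p$, and they agree for $g\ge g_0$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{torsion}]
Since the $\tau_n(g)$ are positive, $H_k(\I_g)$ has torsion exactly when some $H_j(\K)$ with $j\le k$ does. The factors $K(\Z,4i)$ contribute no $p$-torsion in this range. For $4i-3\le k$, the group $\Z/N_i\oplus K_{4i-2}(\Z)$ is finite, and it has $p$-torsion exactly when $p$ divides $N_i$. For the least such $i$, its $p$-part is the first torsion in $H_*(\K)$. It lies in degree $4i-3$, and it occurs in $H_{4i-3}(\I_g)$ with multiplicity $\tau_0=1$.
\end{proof}

\end{document}
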